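\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\LL{\mathcal L}
\def\NN{\mathcal N}
\def\RR{\mathcal R}
\def\X{\mathbb X}
\def\ee{\mathbf e}
\def\nn{\mathbf n}
\def\vv{\mathfrak v}
\def\de{\delta}
\def\e{\varepsilon}
\def\s{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\La{\Lambda}
\def\pa{\partial}
\newcommand{\cc}{\subset\subset}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The singular set of immiscible $N$-clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

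\begin{document}
\begin{abstract}
We study partitions of an open subset of $\R^n$ into immiscible fluids that minimize the interface energy at fixed volumes. The classical regularity theory requires the surface tensions to satisfy strict triangle inequalities, so that no fluid can wet the interface between two others. We remove the strictness. For any number of fluids and in every dimension, the interfaces are analytic outside a closed set of Hausdorff dimension at most $n-2$, and this bound is optimal. The proof rests on a unique continuation theorem for the wetting chambers and on a dimension reduction weighted by their volume.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $n\ge2$ and let a connected open set $\Om\subseteq\R^n$ be filled by immiscible fluids, which occupy the chambers $\E(0),\ldots,\E(N)$ of a cluster $\E$. The \textit{interface energy} in a Borel set $A$ is
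\begin{equation}\label{energy}
\mu_\E(A)=\sum_{h<k}\s_{hk}\,\HH^{n-1}\big(A\cap\pa^*\E(h)\cap\pa^*\E(k)\big),
\end{equation}
where $\pa^*$ is the reduced boundary (see \cite{Ma12}). Our only assumptions on the surface tensions are:
\begin{itemize}
\item[(a)] $\s_{hh}=0$, and $\s_{hk}=\s_{kh}>0$ for $h\ne k$;
\item[(b)] $\s_{ij}\le\s_{ih}+\s_{hj}$ for all $i,j,h$.
\end{itemize}
Condition (b) characterizes the lower semicontinuity of \eqref{energy} \cite{AB90,Wh96}, so it is the natural hypothesis of the existence theory.

The regularity theory has needed more. Almgren \cite{Al76} proved that minimizers at fixed volumes are smooth almost everywhere under a restrictive condition on the $\s_{hk}$. White \cite{Wh96} and Leonardi \cite{Le01} showed that it suffices for (b) to be \textit{strict} for distinct indices, and Morgan \cite{Mo98} described planar minimizers under that hypothesis. Strictness gives an elimination lemma: a ball almost filled by two fluids contains, near its center, no other fluid. If $\s_{ij}=\s_{ih}+\s_{hj}$, a film of fluid $h$ can be inserted between $i$ and $j$ at no cost, and the lemma is false. The problem we address is to determine the size of the singular set in this \textit{wetting} regime.

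One family of such weights is well understood: $\s_{hk}=c_h+c_k$ with $c_0=0$. It includes wet foams and the Cheeger $N$-clusters of Caroccia \cite{Ca17}. Adapting an idea of Barozzi and Massari \cite{BM82}, Caroccia proved that every chamber other than $\E(0)$ is by itself an almost minimizer of the perimeter. The planar structure is described in \cite{BrM98,Ca17,No23}. For wet foams in higher dimension, Maggi, Novack and Restrepo \cite{MNR23} and Wellington \cite{We26} reduce the remaining singularities to a problem for two membranes. For general weights the chambers are not almost minimizers, and no such reduction is available (Remark \ref{wedges}). Our main result is the following.

\medskip
{\large Theorem \ref{main1}.} \textit{Under assumptions {\rm(a)} and {\rm(b)} alone, the interfaces of a cluster minimizing \eqref{energy} at fixed volumes are analytic hypersurfaces of constant mean curvature outside a relatively closed set of Hausdorff dimension at most $n-2$.}
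\medskip

We know of no earlier bound below $n-1$ in the literature in this generality. Almost everywhere regularity of stationary integral varifolds was announced in \cite{OA26}, after a partial result in \cite{HS25}. Those results concern vanishing mean curvature and integer weights. Here the weights are real, and the volume constraints produce a mean curvature that jumps from one interface to another. Sheets may therefore stick together on an open set and then separate, as in the obstacle problem.

The proof of \cite[Theorem 3.6]{Ca17} consists of two moves. First, chambers can always be eroded, and eroding several at once bounds the curvature of their union from one side. Second, an arbitrary competitor becomes admissible once the chambers it may not meet are subtracted from it. Both moves have analogues for the \textit{thicknesses} of the films lying between two chambers. Subtraction resembles the retraction \eqref{retraction}, which gives our comparison inequality. Simultaneous erosion is used in Lemma \ref{lipschitz} to show that the pressures are negligible for very thin films.

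The analytic scheme (superlinear Lipschitz approximation, subtraction of the mean sheet, frequency function) is that of Almgren \cite{Al00} and De Lellis and Spadaro \cite{DS}. A Gehring lemma for the excess measure appears in Hirsch and Spolaor \cite{HS25}. Comparison with exact minimal surfaces at points of infinite order is used in \cite{BD24,BDF25}. We also use the monotonicity formula of Weiss \cite{We99}, and we run Federer's dimension reduction \cite{Fe70} with weighted Hausdorff measures of the kind introduced by Olsen \cite{Ol95}.

Section \ref{statements} contains the precise statements and some comments. In Section \ref{flat} we describe a cluster near a flat interface. Section \ref{uc} proves the unique continuation theorem, and Section \ref{dimension} the bound on the singular set.

\section{Basic definitions and regularity theorems}\label{statements}
Throughout, $m=n-1$. An \textit{$N$-cluster} is a partition $\{\E(h)\}_{h=0}^N$ of $\Om$, up to null sets, into sets of positive measure and locally finite perimeter. It is \textit{minimizing} if $\mu_\E(A)\le\mu_\F(A)$ whenever $A\cc\Om$ is open, $\E(h)\Delta\F(h)\cc A$ and $|\E(h)\cap A|=|\F(h)\cap A|$ for all $h$. We write $\mu=\mu_\E$, and $\pa\E$ for the support of $\mu$ in $\Om$. A minimizing cluster has Lagrange multipliers $p_0,\ldots,p_N$, the \textit{pressures}:
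\begin{equation}\label{first}
\int\dive_{\pa\E}X\,d\mu=\sum_hp_h\int_{\E(h)}\dive X\qquad\text{for all }X\in C_c^\infty(\Om;\R^n).
\end{equation}
A point of $\pa\E$ is \textit{regular} if it has a neighborhood filled by two chambers separated by an analytic hypersurface of constant mean curvature. The other points of $\pa\E$ form the relatively closed \textit{singular set} $\Sigma(\E)$.

\begin{theorem}\label{main1}
Assume {\rm(a)} and {\rm(b)}, and let $\E$ be a minimizing $N$-cluster in $\Om$. Then:
\begin{itemize}
\item[(i)] $\HH^s(\Sigma(\E))=0$ for every $s>n-2$;
\item[(ii)] if $i\ne j$, $\s_{ij}=\s_{ih}+\s_{hj}$ and $\HH^{n-1}(\Om\cap\pa^*\E(i)\cap\pa^*\E(j))>0$, then $\s_{ij}p_h\le\s_{hj}p_i+\s_{ih}p_j$.
\end{itemize}
\end{theorem}

\begin{remark}\label{wedges}
Label four fluids by $\{0,1\}^2$ and let $\s$ be the Hamming distance. The energy is then the sum of two perimeters, so the four wedges cut by two crossing hyperplanes form a minimizing cluster. Hence (i) is optimal, and chambers may have corners of arbitrarily small angle. We make no claim on the $\HH^{n-2}$ measure of $\Sigma(\E)$.
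\end{remark}

\begin{remark}
Assertion (i) fails for almost minimizers. Let $\s_{01}=\s_{12}=1$, $\s_{02}=2$, and let $u\ge0$ be smooth, with a nowhere dense zero set of positive measure. The chambers $\{x_n<-u\}$, $\{|x_n|<u\}$, $\{x_n>u\}$ minimize \eqref{energy} locally up to an error $C\sum_h|\E(h)\Delta\F(h)|$, and their singular set has positive $\HH^{n-1}$ measure.
\end{remark}

\begin{remark}
A Cheeger $N$-cluster is minimizing for $c_h=1/|\E(h)|$, $c_0=0$, in each component of its container, once absent chambers are discarded. So (i) applies to it in every dimension, cusps of the external chamber included.
\end{remark}

\subsection{The role of the minority chambers}
We measure the failure of the elimination lemma by
\[
\vv(A)=\min_{i\ne j}\big|A\setminus(\E(i)\cup\E(j))\big|,
\]
which is monotone in $A$. The substitute for that lemma is the next statement.

\begin{theorem}\label{main2}
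Let $\E$ be as in Theorem \ref{main1} and let $x\in\pa\E$. Suppose that some tangent cone at $x$ is a hyperplane, and that $\vv(B_\rho(x))=O(\rho^p)$ as $\rho\to0$ for every $p$. Then $x$ is regular.
\end{theorem}

\section{Clusters near a flat interface}\label{flat}
\subsection{Technical tools}
Fix $x_0\in\Om$. Since $\Om\setminus\{x_0\}$ is connected, $X\mapsto(\int_{\E(h)}\dive X)_{h=1}^N$ maps $C_c^\infty(\Om\setminus\{x_0\};\R^n)$ onto $\R^N$. Any small change of the volumes can thus be undone by the flows of $N$ fixed fields vanishing near $x_0$, at a cost that is a smooth function of the change. By \eqref{first}, there is a ball $U\ni x_0$ such that
\begin{equation}\label{lagrange}
\mu_\E(U)-\sum_hp_h|\E(h)\cap U|\le\mu_\F(U)-\sum_hp_h|\F(h)\cap U|+C\Big(\sum_h|\E(h)\Delta\F(h)|\Big)^2
\end{equation}
for every $\F$ equal to $\E$ outside a compact subset of $U$. Our theorems are local, so we work at points of a much smaller compact neighborhood $U_0$ of $x_0$. Constants may depend on $n$, on the $\s_{hk}$ and $p_h$, and on the constant in \eqref{lagrange}.

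By \eqref{first}, $\mu$ is the weight of a rectifiable varifold with bounded mean curvature and multiplicity bounded below. We use the following standard facts \cite{Si83,Wh97}.
\begin{itemize}
\item[(V1)] The ratio $e^{C\rho}\mu(B_\rho(x))/(\om_m\rho^m)$ is nondecreasing. Its limit $\vartheta(x)$ at $\rho=0$ is at least $\min_{h\ne k}\s_{hk}$ on $\pa\E$. When rescalings of $\mu$ converge, their supports converge locally in the Hausdorff distance and the density is upper semicontinuous.
\item[(V2)] Rescalings at scales tending to $0$ subconverge to a stationary rectifiable varifold. If its mass ratio about $0$ is a constant $\theta>0$, it is a cone, and its points of density at least $\theta$ form a linear subspace. This subspace has dimension at most $m-1$, unless the cone is a hyperplane of multiplicity $\theta$.
\item[(V3)] The points of $\pa\E$ where no tangent cone is a hyperplane form a set of dimension at most $m-1$.
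\end{itemize}
We denote by $D_\rho(y)$ the open disks of $\R^m$, with $D_\rho=D_\rho(0)$, and by $\pi:\R^n\to\R^m$ the projection.

\begin{lemma}\label{flatlimit}
Let $\E_\ell$ be obtained from $\E$ by rigid motions and dilations of ratio $1/r_\ell\to\infty$, and suppose that $\mu_{\E_\ell}$ converges to the hyperplane $\{x_n=0\}$ with multiplicity $\theta>0$. Then, along a subsequence, $\E_\ell(i)\to\{x_n<0\}$ and $\E_\ell(j)\to\{x_n>0\}$ for some $i\ne j$, and $\theta=\s_{ij}$.
\end{lemma}
\begin{proof}
By (V1) the interfaces lie locally in slabs of width $o(1)$, with a single label $i$ below and a single label $j$ above. By (b), each vertical line crosses interfaces of total weight at least $\s_{ij}$, so $\theta\ge\s_{ij}$. Replacing the cluster in the slab over $D_1$ by a flat interface has lateral cost $o(1)$, so \eqref{lagrange} gives $\theta\le\s_{ij}$.
\end{proof}
We call such a subsequence a \textit{flat sequence} of type $(i,j)$.

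\subsection{Stacks and excess}
Fix $i\ne j$ and put
\[
\s=\s_{ij},\qquad\phi_h=\min\{\s_{ih},\s\},\qquad q_h=p_i+(p_j-p_i)\frac{\phi_h}\s-p_h,
\]
\[
J=\{h\ne i,j:\ \s_{ih}+\s_{hj}=\s\}.
\]
Note that $|\phi_h-\phi_k|\le\s_{hk}$ and $q_i=q_j=0$. Set $\chi=0$ if $q_h\ge0$ for all $h\in J$, and $\chi=1$ otherwise. Two labels $h,k\in J$ are \textit{compatible} if $\s_{hk}=|\phi_h-\phi_k|$. A \textit{chain} is a set of pairwise compatible labels of $J$.

Write points of $\R^N$ as $Z=(Z_*,Z')$, with $Z'=(Z_h)_{h\ne i,j}$ and $|Z'|=\sum|Z_h|$. Let $\X$ be the cone of those $Z$ for which $Z'\ge0$ and the support of $Z'$ is a chain. Subtracting from each thickness the incompatible ones gives a Lipschitz retraction $\RR:\R^N\to\X$. It fixes $Z_*$, sets to zero the $Z_h$ with $h\notin J$, and for $h\in J$ it is
\begin{equation}\label{retraction}
(\RR Z)_h=\big(Z_h-\max\{0,\,Z_k:\ k\in J\text{ incompatible with }h\}\big)^+.
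\end{equation}
Let $0=t_0<\dots<t_L=\s$ be the values of the $\phi_h$, and for $1\le a\le L$ put
\[
\kappa_a=t_a-t_{a-1},\qquad y_a(Z)=\sum_{h\ne i,j}Z_h\Big(1_{\{\phi_h<t_a\}}-1+\frac{\phi_h}\s\Big),\qquad Y_Z=(\sqrt{\kappa_a}\,y_a(Z))_{a=1}^L.
\]
Then $\sum\kappa_ay_a=0$ and $y_{a+1}-y_a=\sum_{\phi_h=t_a}Z_h$. For $Z\in\X$ let $z_a=Z_*+y_a(Z)$. The \textit{stack} of $Z$ is the labeling of $\R$ equal to $i$ below $z_1$, to $j$ above $z_L$, and to $h$ on $(z_a,z_{a+1})$ when $\phi_h=t_a$ and $Z_h>0$. The distance between two labelings is the length of the set where they differ. The stack is a Lipschitz function of $Z\in\X$.

A \textit{cylinder of size $r$} is a choice of orthonormal coordinates, with unit of length $r$, in which $D_1\times(-2M,-M)\subset\E(i)$ and $D_1\times(M,2M)\subset\E(j)$ for some $M\ge1$. It is \textit{short} if $M=1$. We extend the cluster from $D_1\times(-2M,2M)$ to $D_1\times\R$ by the labels $i$ and $j$. We always take $rM$ so small that our competitors, which have height at most $CM$, modify $\E$ only inside $U$. In these units the pressures are $rp_h$, and the constant in \eqref{lagrange} is at most $Cr$. Each subdisk of $D_1$ defines a smaller cylinder.

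Let $F(\xi)=\sqrt{1+|\xi|^2}$. A \textit{reference function} on a subdisk of $D_1$ is a solution of
\begin{equation}\label{cmc}
-\s\dive DF(\nabla g)=r(p_i-p_j),\qquad\|g\|\le1,
\end{equation}
where $\|g\|$ is the largest of the seminorms of $C^{2,1/2}$. It remains one when restricted and rescaled to a subdisk, after subtracting its value at the center. Put $A=D^2F(\nabla g)$, $\nu=(-\nabla g,1)/F(\nabla g)$ and $\phi=\sum\phi_h1_{\E(h)}$.

The \textit{slice} over $x$ assigns to $z\in\R$ the label of the point $(x,g(x)+z)$. Define $W=(W_*,w)$ by letting $w_h(x)$ be the length of the label $h$ in the slice, and
\[
W_*(x)=\int_\R\Big(1_{\{t>0\}}-\frac{\phi(x,t)}\s\Big)dt-g(x).
\]
Thus $W$ is a Lipschitz function of the slice, equal to $Z$ on the stack of $Z$. Let $b(x)$ be the distance from the slice to the stack of $\RR W(x)$. It does not depend on $g$, it vanishes exactly on stacks, and $|W-\RR W|\le Cb$. The \textit{excess measures} are
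\[
e=\pi_\#(\mu-\nu\cdot D\phi)\ge0,\qquad\ee=\ee_g=e+P^+(W)\LL^m,\qquad\text{where }P^\pm(Z)=r\sum_{h\in J}q_h^\pm Z_h.
\]
Let $d\in[0,\infty]$ be the upper density of $\ee$ with respect to $\LL^m$, and let $\tau=\sqrt d\,\LL^m+\ee$. Along a flat sequence, the spherical caps (or planes) solving \eqref{cmc} and tangent to $\{x_n=0\}$ at $0$ satisfy $\|g\|\to0$ and $\ee_g\to0$.

Finally let $f(t)=\sqrt{1+t^2}-1$, which is comparable to $\min\{t,t^2\}$. With $z_a=Z_*+y_a(Z)$ and $|\xi|_A^2=A\xi\cdot\xi$, put
\begin{align*}
\G(\nabla Z)&=\sum_a\kappa_a\big[F(\nabla g+\nabla z_a)-F(\nabla g)-DF(\nabla g)\cdot\nabla z_a\big]\\
&=\tfrac12\big(\s|\nabla Z_*|_A^2+|\nabla Y_Z|_A^2\big)+O(|\nabla Z|^3).
\end{align*}
We have $\G(\nabla Z)\le Cf(|\nabla Z|)$. A superscript $s$ denotes mollification at scale $s$.

\begin{lemma}\label{basic}
In any cylinder the following hold, with $E=\ee(D_1)$.
\begin{itemize}
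\item[(i)] $\pi_\#\mu\le C(\LL^m+e)$ and $|DW|+|Db|\le C\tau$.
\item[(ii)] $1_{\{b>0\}}\LL^m\le Ce$. If $E$ is small, then $\int_{D_1}b\le CE^{1+1/m}$.
\item[(iii)] $e\ge\G(\nabla W)\LL^m$, where $\nabla W$ is the approximate gradient.
\item[(iv)] $f(|\nabla W^s|)\le C\ee^s$ and, if $\overline W$ is the mean of $W$,
\[
\int_{D_1}f(|W-\overline W|)\le CE,\qquad\int_{D_{1-s}}f(|W-W^s|)\le CsE.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Orient the normal $\nn=(\nn',\nn_n)$ of the interface between $h$ and $k$ so that the jump $[\phi]$ is nonnegative. The $\HH^m$ density of $\mu-\nu\cdot D\phi$ is
\begin{equation}\label{density}
(\s_{hk}-[\phi])+\tfrac12[\phi]\,|\nn-\nu|^2\ \ge\ \tfrac12\s_{hk}\big(1-(\nn\cdot\nu)^2\big).
\end{equation}

(i) Let $\tau_0=\pi_\#(\sqrt{1-(\nn\cdot\nu)^2}\,\mu)$, so that $\tau_0(B)^2\le2e(B)\,\pi_\#\mu(B)$ for Borel sets $B$. The derivatives $D'+\nabla g\,D_n$ are orthogonal to $\nu$. Applied to $1_{\E(h)}$, they give measures whose total variations project to at most $C\tau_0$. These are the horizontal derivatives in the variables $(x,z)$. By difference quotients, every Lipschitz function of the slice therefore has variation at most $C\tau_0$. Moreover
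\[
\nu\cdot D\phi=F(\nabla g)D_n\phi-DF(\nabla g)\cdot(D'+\nabla g\,D_n)\phi,\qquad\pi_\#D_n\phi=\s\LL^m,
\]
so $\pi_\#\mu\le e+C\LL^m+C\tau_0$. Young's inequality gives the bound on $\pi_\#\mu$, and differentiation gives $\tau_0\le C\tau$.

(ii) If the weights of the jumps of a slice add up to $\s$, the slice is a stack, by (b). Otherwise they add up to at least $\s+c$, since there are finitely many weights. By the coarea formula,
\[
c\,1_{\{b>0\}}\LL^m\le\pi_\#\big(|\nn_n|\mu-D_n\phi\big).
\]
The density $\s_{hk}|\nn_n|-[\phi]\nn_n$ vanishes unless $[\phi]<\s_{hk}$ or $\nn_n<0$, and in both cases the left side of \eqref{density} is bounded below. This proves the first claim. As $\nabla b=0$ a.e.\ on $\{b=0\}$, (i) gives $|Db|(D_1)\le CE$. The Sobolev--Poincar\'e and H\"older inequalities give the second claim.

(iii) Let $G_a=\{\phi\ge t_a\}$ and $u_a=g+W_*+y_a(W)$. Then $\mu\ge|D\phi|=\sum\kappa_a|D1_{G_a}|$ and $\pi_\#D1_{G_a}=(-Du_a,\LL^m)$. Use $\pi_\#|D1_{G_a}|\ge|\pi_\#D1_{G_a}|$ and take absolutely continuous parts.

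(iv) The three quantities inside $f$ are bounded by convolutions of $C\tau$ with, respectively, the mollifier, $|x|^{1-m}1_{D_2}$ and $|x|^{1-m}1_{D_s}$. Use $f(t+t')\le C(t^2+t')$ to estimate the part coming from $\sqrt d$ in $L^2$ and the part coming from $\ee$ in $L^1$.
\end{proof}

\begin{lemma}[Comparison]\label{comparison}
Let $g$ be a reference function on $D_R$, let $\int_{D_R}b\le1$, and let $Z:D_R\to\X$ be Lipschitz with $|Z|\le CM$. Put $\mathcal J(\rho)=\int_{D_\rho}[\G(\nabla Z)+P^+(Z)+P^-(W-Z)]$. For a.e.\ $\rho<R$,
\begin{equation}\label{cut}
\ee(D_\rho)\le\mathcal J(\rho)+C\int_{\pa D_\rho}(b+|W-Z|)+C\int_{D_\rho}b+Cr\Big(\int_{D_\rho}|W-Z|\Big)^2.
\end{equation}
If $\rho<\rho+\de\le R$ and $O=D_{\rho+\de}\setminus D_\rho$, then
\begin{equation}\label{glue}
\begin{split}
\ee(D_\rho)\le{}&\mathcal J(\rho)+C\ee(O)+C\int_O\Big[|\nabla Z|^2+P^+(Z)+\frac{f(|W-Z|)}{\de^2}+\chi r|W-Z|\Big]\\
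&+\frac C\de\int_{D_{\rho+\de}}b+Cr\Big(\int_{D_{\rho+\de}}|W-Z|\Big)^2.
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Let $\Delta$ denote the change under a compactly supported modification. Since $\pi_\#D\phi=\s(-D(g+W_*),\LL^m)$, equation \eqref{cmc} gives $\Delta\int\nu\cdot D\phi=r(p_i-p_j)\int\Delta W_*$. By the definition of $q_h$,
\[
\sum_hrp_h\,\Delta|\E(h)|=r(p_i-p_j)\int\Delta W_*-r\sum_{h\ne i,j}q_h\int\Delta w_h.
\]
So \eqref{lagrange} says that $\E$ minimizes the total mass of $e+r\sum q_hw_h\LL^m$, up to the quadratic error.

Replace the slices over $D_\rho$ by the stacks of $Z$. The new interfaces over $D_\rho$ lie on the Lipschitz graphs of $g+z_a$ and separate consecutive labels of a stack. Hence the new energy there is $|D\phi|$, and the new measure $e$ is $\G(\nabla Z)\LL^m$. The old and new slices are at distance at most $C(b+|W-Z|)$, which bounds both the lateral interface and the change of volume. As $w_h\le b$ for $h\notin J$, \eqref{cut} follows.

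For \eqref{glue}, let $\zeta$ be a cutoff equal to $0$ on $D_{\rho+\de/4}$ and to $1$ outside $D_{\rho+\de/2}$. Apply \eqref{cut} to $\widetilde Z=\RR(Z+\zeta(W^s-Z))$, average over radii in $(\rho+\de/2,\rho+3\de/4)$, and let $s\to0$. The gradient term is bounded by Lemma \ref{basic}(iv), and the term $P^+$ by $\widetilde Z_h\le Z_h+w_h^s$. In the limit $|W-\widetilde Z|\le C(b+|W-Z|)$ everywhere, and $|W-\widetilde Z|\le Cb$ where $\zeta=1$.
\end{proof}

\subsection{The choice of the reference function}
With a suitable $g$, the excess is controlled by the volume $v=\int_{D_1}|w|$ of the minority chambers alone.

\begin{proposition}\label{reference}
There are $K$ and $\de_0\in(0,1/4)$ with the following property. In a short cylinder, suppose that $\|g\|\le1/2$, $0<\de\le\de_0$ and $\ee_g(D_1)\le E\le\de^K$. Let $E_*>0$ satisfy $E_*\ge v^2+\chi rv$. Then there is a reference function $\tilde g$ on $D_{1-\de}$ with
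\[
\|\tilde g-g\|\le E^{1/3},\qquad\ee_{\tilde g}(D_{1-\de})\le\de^{-K}E_*.
\]
\end{proposition}
\begin{proof}
\textit{Step one: the mean sheet.} Testing \eqref{first} with $\zeta(x)e_n$, cut off inside $\E(i)$ and $\E(j)$, gives
\[
-\int\nn_n\,\nn'\cdot\nabla\zeta\,d\mu=r(p_i-p_j)\int\zeta=\s\int DF(\nabla g)\cdot\nabla\zeta.
\]
For $\nn_n>0$ we have $-\nn'=DF(-\nn'/\nn_n)$. Hence, by Taylor's formula near $\nu$ and trivially elsewhere,
\[
-\nn_n\nn'=\nn_nDF(\nabla g)-A(\nn'+\nn_n\nabla g)+O(|\nn-\nu|^2).
\]
By \eqref{density}, replacing $\mu$ by $|D\phi|$ and dropping the remainder costs at most $Ce$. The two main terms project to $\s DF(\nabla g)\LL^m+\s A\,DW_*$. Thus $\dive(A\,DW_*)=\dive\xi$ for a measure $\xi$ with $|\xi|\le Ce$.

\textit{Step two: one improvement.} We claim that there is $K_1$ such that, if $1/2\le\rho\le1$, $\|g\|\le3/4$, $\de$ is small and $\ee_g(D_\rho)\le E\le\de^{K_1}$, then some reference function $\tilde g$ on $D_{\rho-\de}$ satisfies
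\begin{equation}\label{onestep}
\|\tilde g-g\|\le E^{2/5},\qquad\ee_{\tilde g}(D_{\rho-\de})\le E/4+\de^{-K_1}E_*.
\end{equation}
Let $s=E^{1/(m+1)}$. As $A$ is Lipschitz, $\dive(A\nabla W_*^s)=\dive\xi_1$ with $|\xi_1|\le C(\ee^s+s\tau^s)$. Therefore
\[
\|\xi_1\|_{L^2}^2\le C(s^{-m}E^2+s^2E)\le CsE,\qquad\|\nabla W_*^s\|_{L^2}^2\le CE.
\]
Solve $\dive(A\nabla\psi)=0$ in $D_{\rho-\de/4}$ with boundary values $W_*^s$. Then $\|\psi-W_*^s\|_{H^1}^2\le CsE$, and by Schauder estimates $\|\psi-\psi(0)\|\le C\de^{-C}\sqrt E$ on $D=D_{\rho-\de/2}$. The linearization of \eqref{cmc} at $g$ is $\dive(A\nabla\,\cdot)$. The contraction principle in $C^{2,1/2}(\overline D)$ thus gives a solution
\[
\tilde g=g+\psi-\psi(0)+\psi_1,\qquad\psi_1=0\text{ on }\pa D,\qquad\|\psi_1\|\le C\de^{-C}E.
\]
Let $\widetilde W$ correspond to $\tilde g$, and let $Z=(\psi(0),0)$. Use Lemma \ref{basic}(iv) at scale $s$ for $W_*$ and at scale $\de^3$ for $w$, together with Lemma \ref{basic}(ii). For $K_1$ large we get
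\[
\Xi:=\int_D\big[f(|\widetilde W-Z|)+b\big]+\chi rv\le C\de^3E+C\de^{-3m}E_*.
\]
Since $\widetilde W-Z$ is bounded, \eqref{glue} gives
\[
\ee_{\tilde g}(D_t)\le C\ee_{\tilde g}(D_{t'}\setminus D_t)+C(t'-t)^{-2}\,\Xi\qquad\text{for }t<t'\le\rho-\de/2.
\]
Hole filling and the iteration lemma \cite[Lemma 6.1]{Gi03} yield $\ee_{\tilde g}(D_{\rho-\de})\le C\de^{-2}\Xi$. This proves \eqref{onestep}.

\textit{Step three: iteration.} Let $K=2K_1$, $E_l=2^{-l}E$ and $\de_l=\max\{E_l,4E_*/E_l\}^{1/K_1}$. By \eqref{onestep}, the bound $E_l$ improves to $E_{l+1}$ at the price of $\de_l$ in the radius. We repeat this as long as $E_l>\de^{-K}E_*$. Both terms in $\de_l$ are geometric sequences bounded by $C\de^2$, so $\sum\de_l\le C\de^2\le\de$. Also $\sum E_l^{2/5}\le E^{1/3}$.
\end{proof}

The next lemma is analogous to the nondegeneracy of minimizers in the unstable obstacle problem \cite{MW07}.

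\begin{lemma}\label{nucleation}
Let $\chi=1$. There is $c>0$ such that $v\ge cr$ in every short cylinder with $r\le c$, $\|g\|\le1/2$ and $\ee_g(D_1)\le c$.
\end{lemma}
\begin{proof}
Otherwise $r\to0$, $\ee_g(D_1)\to0$ and $v=o(r)$ along a sequence. By Proposition \ref{reference} we may assume $\ee(D_{3/4})=o(r^2)$. Then $\int_{D_{3/4}}|W-(c_*,0)|^2=o(r^2)$ for suitable constants $c_*$. Take $h\in J$ with $q_h<0$ and a nonzero $\zeta\ge0$ in $C_c^\infty(D_{1/2})$. Let $Z_*=c_*$, $Z_h=\theta r\zeta$, and let the other components vanish. By \eqref{glue},
\[
0\le C\theta^2r^2+q_h\theta r^2\int\zeta+o(r^2),
\]
which is false for small $\theta>0$.
\end{proof}

\section{Unique continuation}\label{uc}
\subsection{Technical lemmas}
In this subsection $\chi=0$, and we write $P=P^+$.

\begin{lemma}\label{reverse}
In any cylinder with $\ee(D_1)$ sufficiently small,
\[
\ee(D_{1/2})\le2^{-m-1}\ee(D_1)+C\Big(\int_{D_1}\sqrt d\Big)^2.
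\]
\end{lemma}
\begin{proof}
Let $E=\ee(D_1)$ and $\tau_1=\tau(D_1)=\int\sqrt d+E$. For small $\theta$, choose an annulus $O\subset D_{3/4}\setminus D_{1/2}$ of width $\theta$ with $\ee(O)\le C\theta E$. Let $s=\theta^3$ and let $Z$ be the constant $\RR(W^s(0))$. Since $|\nabla W^s|\le C_\theta\tau_1$, Lemma \ref{basic} gives
\[
\int_{D_{3/4}}|W-Z|\le C_\theta\tau_1,\qquad\int_{D_{3/4}}f(|W-Z|)\le C\theta^3E+C_\theta(\tau_1^2+E^{1+1/m}).
\]
Almost everywhere $P(Z)\le d+Cr|W-Z|$. At a point where $\sqrt d$ and $|W-Z|$ are at most three times their means on $D_{3/4}$, this gives $P(Z)\le C_\theta(\tau_1^2+r\tau_1)$.

A second competitor is obtained by setting to zero the $Z_h$ with $q_h>0$. These components are at most $C_\theta\int w_h\le C_\theta E/r$, and for this competitor $P$ vanishes. Applying \eqref{glue} to both, we find
\[
\ee(D_{1/2})\le C\theta E+C_\theta\big(\tau_1^2+E^{1+1/m}+\min\{r\tau_1,E^2/r^2\}\big).
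\]
The minimum is at most $(\tau_1E)^{2/3}$. We conclude by Young's inequality, choosing first $\theta$ and then $E$ small.
\end{proof}

Now fix a cylinder whose subcylinders over the disks $D_R$, $R\le1$, are all short. Constants may depend on its size $r$. Put
\[
Q=|Y_W|^2+\sum_{h\notin J\cup\{i,j\}}w_h^2,\qquad T(\rho)=\int_{D_\rho}Q.
\]
The function $Q$ is comparable to $|w|^2$ and does not depend on $g$. We call $(g,R,\de,E)$ \textit{admissible} if $g$ is a reference function on $D_R$ and
\[
\|g\|\le1/2,\qquad0<\de\le R/10,\qquad\ee_g(D_R)+T(R)\le E\le\de^{K_2}.
\]
The exponents $\gamma,\gamma_1$ below do not depend on $K_2$. We take $K_2$ so large that the factors $C\de^{-C}$ we meet are absorbed by small powers of $E$.

\begin{lemma}\label{gehring}
There is $\gamma\in(0,1)$ such that $\ee(D_{R-\de}\cap\{d>E^{3/4}\})\le E^{1+\gamma}$ for admissible data.
\end{lemma}
\begin{proof}
Let $\Phi(\lambda,t)=\ee(D_t\cap\{d>\lambda\})$ and $\de'=\de/\log(1/E)$. Take $E^{7/8}\le\lambda\le E^{3/4}$ and $t\le R-\de'$. For $x\in D_t$ with $d(x)>\lambda$, let $\rho\le\de'$ be the largest radius for which the mean of $\ee$ on $D_\rho(x)$ is at least $\lambda$. Then $\rho<\de'/10$, and the means on $D_{2\rho}(x)$ and $D_{10\rho}(x)$ are less than $\lambda$. By Lemma \ref{reverse}, the mean of $\sqrt d$ on $D_{2\rho}(x)$ is at least $c\sqrt\lambda$. Vitali's lemma gives, for constants $c<1<C_1,C_2$,
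\[
\Phi(\lambda,t)\le C\sqrt\lambda\int_{D_{t+\de'}\cap\{d>c\lambda\}}\sqrt d\le C_1\Phi(c\lambda,t+\de')-\big(C_1-\tfrac12\big)\Phi(C_2\lambda,t+\de'),
\]
where we split the integral at $d=C_2\lambda$. Hence $\Phi(C_2\lambda,t)\le\frac{C_1}{C_1+1/2}\Phi(c\lambda,t+\de')$. Iterate this $\lfloor c'\log(1/E)\rfloor$ times, with $c'$ a small constant, starting from $\Phi\le E$.
\end{proof}

\begin{lemma}\label{lipschitz}
Let $\gamma_1=\gamma/11$. Given admissible data, let $A_*$ be a symmetric matrix field with $\Lip A_*\le C$ and $|A_*-A|\le E^{1/5}$ on $D_{R-\de}$. There is a Lipschitz map $Y:D_{R-4\de}\to\R^L$ with
\[
\int(|Y|^2+|\nabla Y|^2)\le CE,\qquad\int\big|Q-|Y|^2\big|\le E^{1+\gamma_1},
\]
such that, for all Lipschitz functions $\zeta$ and fields $\xi$ vanishing outside $D_{R-4\de}$,
\begin{align}
\Big|\int\zeta|\nabla Y|_{A_*}^2+\tfrac12A_*\nabla\zeta\cdot\nabla|Y|^2\Big|&\le E^{1+\gamma_1}\|\zeta\|_{W^{1,\infty}},\label{outer}\\
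\Big|\int|\nabla Y|_{A_*}^2\dive\xi-2\sum_aA_*\nabla Y_a\cdot(D\xi)^T\nabla Y_a\Big|&\le C\int|\xi||\nabla Y|^2+E^{1+\gamma_1}\|\xi\|_{W^{1,\infty}}.\label{inner}
\end{align}
\end{lemma}
\begin{proof}
\textit{Step one: truncation.} Let $\Gamma$ be the set of $x\in D_{R-2\de}$ such that the mean of $\ee$ on $D_\rho(x)$ is at most $E^{\gamma/2}$ for all $\rho\le\de$. Lemma \ref{gehring} and the maximal inequality give $|D_{R-2\de}\setminus\Gamma|\le CE^{1+\gamma/2}$. By Lemma \ref{basic}(ii), $b=0$ and $W\in\X$ a.e.\ on $\Gamma$.

The corresponding means of $|DW|$ are at most $CE^{\gamma/4}$, and so is $|\nabla W^\de|$. Hence $W$ is $CE^{\gamma/4}$-Lipschitz on a subset of $\Gamma$ of full measure. Extending, truncating and composing with $\RR$, we get a bounded map $V:D_{R-2\de}\to\X$ with $\Lip V\le CE^{\gamma/4}$ and $V=W$ a.e.\ on $\Gamma$. It satisfies
\[
\int(b+|W-V|)\le CE^{1+\gamma/2},\qquad\int_{D_{R-2\de}\setminus\Gamma}|\nabla V|^2\le CE^{1+\gamma},\qquad\int|\nabla V|^2\le CE.
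\]
We take $Y=Y_V$, and the first two estimates follow.

Let $Z=(V_*,Z')$ take values in $\X$, with $Z=V$ outside $D_{R-3\de}$, $\Lip Z\le E^{\gamma/5}$ and $\int|\nabla Z|^2\le CE$. Use \eqref{cut} at a suitable radius in $(R-3\de,R-2\de)$, Lemma \ref{basic}(iii) and the expansion of $\G$. We obtain
\begin{equation}\label{almost}
\int\tfrac12|\nabla Y|_{A_*}^2+P(V)\le\int\tfrac12|\nabla Y_Z|_{A_*}^2+P(Z)+C\|Z-V\|_{L^1}^2+CE^{1+\gamma/5}.
\end{equation}

\textit{Step two: erosion.} We claim that
\begin{equation}\label{nopressure}
\int_{D_{R-4\de}}P(V)\le CE^{1+\gamma/5}.
\end{equation}
Let $\Pi$ be the nearest point projection onto the convex cone $\{z_1\le\dots\le z_L\}$ for the norm $(\sum\kappa_az_a^2)^{1/2}$. It is $1$-Lipschitz. If $z=\Pi u$ and $z_a<z_{a+1}$, then $z_a$ may be raised and $z_{a+1}$ lowered within the cone, so $z_a\ge u_a$ and $z_{a+1}\le u_{a+1}$. Therefore $z_{a+1}-z_a\le(u_{a+1}-u_a)^+$ in all cases.

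Let $t=CE^{3/4}$, with $C$ so large that $rq_ht\ge E^{3/4}$ whenever $q_h>0$. Let $\zeta$ be a cutoff equal to $1$ on $D_{R-4\de}$ and to $0$ outside $D_{R-3\de}$. Put $u_a=y_a(V)-at\zeta$ and $z=\Pi u$. For $h\in J$ with $\phi_h=t_a$ define
\[
Z_h=\min\{V_h,\,z_{a+1}-z_a\},
\]
and keep the other components of $V$. Then $Z\in\X$ and $Z_h\le(V_h-t\zeta)^+$. Moreover $(y_a(Z))_a$ is $z$ minus its weighted mean, so $|\nabla Y_Z|_{A_*}^2\le\sum\kappa_a|\nabla u_a|_{A_*}^2$. By \eqref{almost},
\[
r\sum_{h\in J}q_h\int_{D_{R-4\de}}\min\{V_h,t\}\le C\big(\de^{-1}t\sqrt E+\de^{-2}t^2+E^{1+\gamma/5}\big)\le CE^{1+\gamma/5}.
\]
If $q_h>0$, then $d>E^{3/4}$ a.e.\ on $\{w_h>t\}$. By Lemma \ref{gehring} this set contributes at most $E^{1+\gamma}$ to $\int P(W)$. The bound on $\int|W-V|$ now gives \eqref{nopressure}.

\textit{Step three: variations.} Normalize $\zeta$ and $\xi$ in $W^{1,\infty}$. Use \eqref{almost} with $Z'=(1+t\zeta)V'$ and with $Z'=V'\circ(\mathrm{id}+t\xi)^{-1}$, where now $t=\pm E^{\gamma/10}$. By \eqref{nopressure} the integral of $P$ changes by $O(E^{1+\gamma/5})$. The terms of second order are $O(t^2E)$, and the displacement of $A_*$ contributes at most $C|t|\int|\xi||\nabla Y|^2$. Dividing by $|t|$ gives \eqref{outer} and \eqref{inner}.
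\end{proof}

We use a weighted frequency function in the style of \cite{GL86,Ku00}, written in terms of $Q$ alone. Suppose that $A_*(0)=\mathrm{Id}$ and that $R$ is small. Let $\alpha=A_*x\cdot x/|x|^2$ and $\om=(\rho^2-|x|^2)^+$, and put
\[
H(\rho)=\int Q\,\alpha\,\om^2,\qquad I(\rho)=-\int Q\dive(\om^2A_*x),\qquad\NN=I/H.
\]
Both $H$ and $I$ are of class $C^1$, and $H$ is nondecreasing. Since $\alpha=1+O(|x|)$ and $\dive(A_*x)=m+O(|x|)$, differentiation gives
\begin{equation}\label{Hprime}
\rho H'=(m+4+O(\rho))H+I.
\end{equation}

\begin{lemma}\label{frequency}
In the setting of Lemma \ref{lipschitz}, suppose that $\de\le\rho\le R-4\de$ and $H(\rho)\ge E^{1+\gamma_1/4}$. Then $\NN(\rho)\ge-1$ and $\NN'(\rho)\ge-C(\NN(\rho)+2)$.
\end{lemma}
\begin{proof}
Write $\approx$ for equality up to $O(E^{1+\gamma_1})$. Let $\dot Y=(A_*x\cdot\nabla)Y$ and
\[
\mathcal D=\int\om^3|\nabla Y|_{A_*}^2,\qquad\mathcal B=\int\om^2|\dot Y|^2/\alpha.
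\]
Replacing $Q$ by $|Y|^2$ gives $H\approx\int\alpha\om^2|Y|^2$ and $I\approx2\int\om^2Y\cdot\dot Y$. All these integrals are $O(E)$, so $I^2\le4\mathcal BH+CE^{2+\gamma_1}$. From \eqref{outer} with $\zeta=\om^3$ and $\zeta=\pa_\rho\om^3$ we get $\mathcal D\approx3I$ and $\mathcal D'\approx3I'$. In particular $\NN\ge-1$.

The field $\xi_0=A_*x/\alpha$ satisfies $\xi_0\cdot x=|x|^2$ and $D\xi_0=\mathrm{Id}+O(|x|)$. With $\xi=\om^3\xi_0$, \eqref{inner} reads
\[
(m-2+O(\rho))\mathcal D-6\int|x|^2\om^2|\nabla Y|_{A_*}^2+12\mathcal B\approx0.
\]
The middle term equals $6\mathcal D-\rho\mathcal D'$. Hence $\rho I'\approx(m+4+O(\rho))I+4\mathcal B$. With \eqref{Hprime} we obtain
\[
\rho\NN'\ge-C\rho|\NN|-CE^{2+\gamma_1}/H^2,
\]
and the last quotient is at most $CE^{\gamma_1/2}\le\de\le\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\begin{proof}
\textit{Step one: flatness at all scales.} Let $x=0$. By Lemma \ref{flatlimit} there is a short cylinder centered at $0$ for which the size $r_0$, the norm $\|g\|$ and the excess are as small as we like. In any small short cylinder of size $r$ centered at $0$, the chambers $i$ and $j$ are the two largest in $B_{3r}$. Hence $v\le r^{-n}\vv(B_{3r})=O(r^p)$ for all $p$.

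Consider a sequence of such cylinders with $g(0)=0$, $\|g\|\le1/4$, and $r$, $v$, $\ee(D_1)$ tending to $0$. By Lemma \ref{basic}, along a subsequence $\phi\to\s1_{\{x_n>g_\infty+c\}}$. Thus $\mu$ converges to the graph of $g_\infty+c$ with multiplicity $\s$. By (V1) the supports converge too, and $c=0$. Consequently, when $r$, $v$ and the excess are small, the cylinder of half the size is again short.

We may therefore apply Proposition \ref{reference} repeatedly, with $\de=\de_0$ and $E_*=v^2+rv+e^{-1/r}$, at the sizes $r=2^{-l}r_0$. The excesses and the increments of the reference functions are $O(r^p)$ for all $p$, and the sum of the increments is small. So the slopes at $0$ converge and the tangent hyperplane is unique. By Lemma \ref{nucleation}, $\chi=0$.

We repeat the construction in coordinates where this hyperplane is horizontal, and take one of the sizes, sufficiently small, as unit of length. All the cylinders over $D_R$, $R\le1$, are then short. For dyadic $R$ there are reference functions on $D_R$ with $\|g\|\le1/4$ and $\ee_g(D_R)=O(R^p)$. Also $T(R)=O(R^p)$, for all $p$.

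If $T(\rho)=0$ for some $\rho>0$, only $\E(i)$ and $\E(j)$ are present near $0$. Their interface has constant mean curvature and density one at $0$, so $0$ is regular by Allard's theorem \cite{Si83} and elliptic regularity. We assume that $T(\rho)>0$ for all $\rho>0$ and seek a contradiction.

\textit{Step two: one coefficient field for all scales.} Let $\beta=\gamma_1/16$. Take $R_0$ dyadic and small, and put
\[
E_0=R_0^{8K_2},\qquad E_{l+1}=E_l^{1+\beta},\qquad\de_l=E_l^{1/K_2}.
\]
We may assume that $T(\rho)\le\rho^{16K_2}$ for $\rho\le R_0$, that $\de_{l+1}\le2^{-8}\de_l$, and that $(g_0,R_0,\de_0,E_0)$ is admissible with $\|g_0\|\le1/4$. Define
\[
\rho_l=\max\{\rho\le R_l:\ T(\rho)\le E_l^{1+2\beta}\},\qquad R_{l+1}=\rho_l-\de_l.
\]
Call $l$ \textit{active} if $\rho_l<R_l$. In that case $T(\rho_l)=E_l^{1+2\beta}\ge\de_l^{2K_2}$, so $\rho_l\ge\de_l^{1/8}$. By induction, $R_l\ge\rho_l\ge\de_l^{1/8}$ for all $l$. Since $T(R_l)\to0$, we have $R_l\to0$.

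Proposition \ref{reference}, rescaled to $D_{\rho_l}$, gives $g_{l+1}$ on $D_{R_{l+1}}$ with $\|g_{l+1}-g_l\|\le E_l^{1/4}$ and with excess at most $C\de_l^{-C}T(\rho_l)$. So all the data $(g_l,R_l,\de_l,E_l)$ are admissible. Let $A_l=D^2F(\nabla g_l)$, and let $\zeta_l$ be a cutoff equal to $1$ on $D_{R_l-\de_l}$ and to $0$ outside $D_{R_l}$. Put
\[
A_*=A_0+\sum_{l\ge0}\zeta_{l+1}(A_{l+1}-A_l).
\]
Then $\Lip A_*\le C$, and $|A_*-A_l|\le E_l^{1/5}$ on $D_{R_l-\de_l}$. Since $R_l^{-m}E_l\to0$ and the tangent hyperplane is horizontal, $\nabla g_l(0)\to0$. Thus $A_*(0)=\mathrm{Id}$, and Lemma \ref{frequency} applies for every $l$ with the same functions $H$ and $\NN$. Note that
\begin{equation}\label{active}
H(\rho_l+\de_l)\ge\tfrac12\de_l^4\,T(\rho_l)\ge E_l^{1+3\beta}\qquad\text{for active }l.
\end{equation}

\textit{Step three: the frequency stays bounded.} We have $\sum(R_l-R_{l+1})=R_0$, while $\sum\sqrt{\de_l}\le CR_0^4$. So there is $k$ with $R_k-\rho_k\ge\sqrt{\de_k}$. On $[\rho_k+\de_k,R_k-4\de_k]$ we have $E_k^2\le H\le1$. By the mean value theorem for $\log H$ and by \eqref{Hprime}, some $\rho_*$ in this interval satisfies
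\[
\NN(\rho_*)+2\le N_*:=\de_k^{-2/3}.
\]
Suppose that $\NN+2\le2N_*$ on $[\rho,\rho_*]$. We show that Lemma \ref{frequency} applies at $\rho$. Let $l\ge k$ be the largest index with $\rho\le R_l-4\de_l$, and let $l'$ be the largest active index in $[k,l]$. Then
\[
\rho>R_{l+1}-4\de_{l+1}=\rho_{l'}-(\de_{l'}+\dots+\de_l)-4\de_{l+1}\ge\rho_{l'}-4\de_{l'}\ge\tfrac12\de_{l'}^{1/8}.
\]
Also $\rho_{l'}+\de_{l'}\le\rho_*$. If $\rho<\rho_{l'}+\de_{l'}$, then \eqref{Hprime} gives
\[
\log\frac{H(\rho_{l'}+\de_{l'})}{H(\rho)}\le CN_*\de_{l'}^{7/8}\le1.
\]
Otherwise the same bound holds by monotonicity. By \eqref{active}, $H(\rho)\ge E_l^{1+4\beta}$, as required.

The argument applies at every point of $[\rho,\rho_*]$. Integrating Lemma \ref{frequency}, we get $\NN(\rho)+2\le e^{CR_0}N_*<2N_*$. By continuity, $\NN$ is bounded on $(0,\rho_*]$. Then \eqref{Hprime} gives $H(\rho)\ge c\rho^p$ for some $p$. As $H\le CT$, this contradicts the decay of $T$.
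\end{proof}

\section{The singular set $\Sigma(\E)$}\label{dimension}
\subsection{Technical lemmas}
We first identify the linearized problem. Some films are allowed to be much thicker than their oscillation; their labels will form the set $J_\infty$.

\begin{proposition}\label{compact}
Consider cylinders with the same labels $i,j$, with $r_\ell\to0$, $\|g_\ell\|\to0$ and $\ee_\ell(D_1)\le C\e_\ell^2\to0$. Assume that $r_\ell/\e_\ell\to\La\in[0,\infty]$, with $\La<\infty$ if $\chi=1$. Along a subsequence there are a chain $J_\infty$ and vectors $c_\ell$, supported in $J_\infty\cup\{*\}$, such that $(W_\ell-c_\ell)/\e_\ell\to V$ in $L^1(D_1)$ and the following hold.
\begin{itemize}
\item[(i)] $V\in H^1(D_1;\X_\infty)$. Here $\X_\infty$ is the cone of those $Z$ such that $Z_h\ge0$ for $h\notin J_\infty$, the union of $J_\infty$ with the support of $Z'$ is a chain and, if $\La=\infty$, $Z_h=0$ whenever $q_h>0$.
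\item[(ii)] Let $P_\infty^\pm(Z)=\La\sum_{h\in J}q_h^\pm Z_h$ if $\La<\infty$, and $P_\infty^\pm=0$ otherwise. Put $P_\infty=P_\infty^+-P_\infty^-$ and $\G_\infty(\nabla Z)=\frac12(\s|\nabla Z_*|^2+|\nabla Y_Z|^2)$. Then $V$ minimizes $\int\G_\infty+P_\infty$ under compactly supported changes with values in $\X_\infty$.
\item[(iii)] $\e_\ell^{-2}\ee_\ell\rightharpoonup(\G_\infty(\nabla V)+P_\infty^+(V)+c_\infty)\LL^m$ in $D_1$, for a constant $c_\infty\ge0$.
\end{itemize}
If $\int|w_\ell|\le C\e_\ell$, then $J_\infty=\emptyset$.
\end{proposition}
\begin{proof}
Passing to a subsequence, each mean $\overline w_{\ell,h}/\e_\ell$ either is bounded or tends to infinity. Let $J_\infty$ be the set of labels of the second kind, and let $c_\ell$ consist of the components of $\overline W_\ell$ in $J_\infty\cup\{*\}$. Since $|DW_\ell|(D_1)\le C\e_\ell$, we get a limit $V$. As $W_\ell\in\X$ outside a set of measure $C\e_\ell^2$, the set $J_\infty$ is a chain and $V$ satisfies the sign and chain conditions.

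If $h\in J$ and $q_h>0$, then $\int w_{\ell,h}\le C\e_\ell^2/r_\ell$. So $h\notin J_\infty$ when $\La>0$, and $V_h=0$ when $\La=\infty$. We may assume that $\e_\ell^{-2}P^+(c_\ell)\to c_\infty$ and that $\e_\ell^{-2}\ee_\ell$ converges weakly to a measure $\mathfrak m$.

By Lemma \ref{basic}(i), the singular part of $DW_\ell$ and the part where $|\nabla W_\ell|>\sqrt{\e_\ell}$ have mass $o(\e_\ell)$. The rest, divided by $\e_\ell$, is bounded in $L^2$. So $V\in H^1$, and by Lemma \ref{basic}(iii) and lower semicontinuity, $\mathfrak m$ is at least the measure in (iii).

Let $Z:D_1\to\X_\infty$ be Lipschitz. Then $c_\ell+\e_\ell Z\in\X$ for large $\ell$. By Lemma \ref{basic}(iv), letting first $\ell\to\infty$ and then $s\to0$,
\[
\limsup\e_\ell^{-2}\int_Of(|W_\ell-c_\ell-\e_\ell Z|)\le C\int_O|V-Z|^2\qquad\text{for }O\cc D_1.
\]
Dividing \eqref{glue} by $\e_\ell^2$ we obtain, with $C$ now depending on the sequence,
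\begin{align*}
\mathfrak m(D_\rho)\le{}&\int_{D_\rho}\big[\G_\infty(\nabla Z)+P_\infty^+(Z)+c_\infty+P_\infty^-(V-Z)\big]\\
&+C\mathfrak m(\overline O)+C\int_O\big[1+|Z|+|\nabla Z|^2+\de^{-2}|V-Z|^2\big].
\end{align*}
Formula \eqref{retraction}, applied to the allowed labels outside $J_\infty$, shows that $\X_\infty$ is a Lipschitz retract. By Lipschitz truncation, the inequality extends to all $Z\in H^1(D_1;\X_\infty)$. Choose $\rho$ with $\mathfrak m(\pa D_\rho)=0$, take $Z=V$ outside $D_\rho$, and let $\de\to0$. The second line disappears. The choice $Z=V$ gives (iii), and a general $Z$ then gives (ii).
\end{proof}

\begin{lemma}\label{morrey}
There is $\e_0>0$ such that, in any cylinder where $r$, $\|g\|$ and $\ee(D_1)$ are at most $\e_0$, some $\theta\in[\e_0,1/2]$ satisfies
\[
\theta^{2-m}\ee(D_\theta)\le\tfrac14\ee(D_1)+\chi r^2/\e_0.
\]
\end{lemma}
\begin{proof}
Otherwise apply Proposition \ref{compact} to counterexamples for $\e_0=1/\ell$, with $\e_\ell^2=\ee_\ell(D_1)$. If $\chi=1$, the failure at $\theta=1/2$ forces $\La=0$. So in all cases $P_\infty(V)=P_\infty^+(V)\ge0$, and $\theta^{2-m}\mathfrak m(D_\theta)\ge1/4$ for all $\theta\le1/2$. The variations $(1+t\zeta)V$ show that $u=\s V_*^2+|Y_V|^2$ satisfies
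\[
\Delta u=4\G_\infty(\nabla V)+2P_\infty(V)\ge2(\mathfrak m-c_\infty\LL^m).
\]
The mean of $u$ on $\pa D_\theta$ then has derivative at least $c/\theta$ for small $\theta$. It tends to $-\infty$ as $\theta\to0$, although $u\ge0$.
\end{proof}

\begin{definition}
Fix $i\ne j$. A \textit{blow-up} is a triple $(V,\La,S)$, with $S\subseteq\overline D_1$ compact and nonempty, for which there are a flat sequence of type $(i,j)$ and positive numbers $\e_\ell\to0$ such that
\[
\int_{D_2}|w_\ell|\le2\e_\ell,\qquad\frac{w_\ell}{\e_\ell}\to V\ \text{ in }L^1_{\rm loc}(D_2),\qquad\frac{r_\ell}{\e_\ell}\to\La\in[0,\infty],
\]
and $S\times\{0\}$ lies within distance $o(1)$ of the points where $\E_\ell$ has density at least $\s$. The blow-up is \textit{pure} if $\La\in\{0,\infty\}$.
\end{definition}
From now on $V$ has only thickness components. If $x\in S$, $\rho<1/2$ and $t=\rho^{-m}\int_{D_{2\rho}(x)}|V|>0$, rescaling the flat sequence shows that
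\begin{equation}\label{rescale}
\Big(\frac{V(x+\rho\,\cdot)}t,\ \frac{\La\rho^2}t,\ \frac{S-x}\rho\cap\overline D_1\Big)
\end{equation}
is again a blow-up.

\begin{proposition}\label{blowups}
The following statements hold.
\begin{itemize}
\item[(i)] For any flat sequence with $\int_{D_2}|w_\ell|\le2\e_\ell\to0$, the maps $w_\ell/\e_\ell$ subconverge in $L^1_{\rm loc}(D_2)$. The family of blow-ups is sequentially compact, the sets $S$ converging in the Hausdorff distance.
\item[(ii)] For $R<2$, every blow-up satisfies $\|V\|_{H^1(D_R)}\le C_R$. It minimizes $\int\frac12|\nabla Y_V|^2+P_\infty(V)$ locally, among maps into a cone, and $P_\infty=0$ if it is pure.
\item[(iii)] If $y\in S$, the mean of $|V|$ on $D_\rho(y)$ tends to $0$ with $\rho$.
\end{itemize}
\end{proposition}
\begin{proof}
By Lemma \ref{nucleation}, $\chi r_\ell\le C\e_\ell$. Proposition \ref{reference} then gives reference functions on $D_R$ with $\|g_\ell\|\to0$ and $\ee_\ell(D_R)\le C_R\e_\ell^2$. Proposition \ref{compact} yields the first part of (i), and (ii). Given a sequence of blow-ups, choose a sufficiently late term from each defining sequence. These terms form a flat sequence, and the second part of (i) follows from the first.

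For (iii), take points $x_\ell\to(y,0)$ of density at least $\s$, and let $\Psi(\rho)=\rho^{2-m}\ee_\ell(D_\rho(\pi x_\ell))$. We have $\Psi(1/2)\le C\e_\ell^2$. As long as $\rho^{-2}\Psi(\rho)\le\e_0$, Lemma \ref{morrey} gives $\theta\in[\e_0,1/2]$ with
\[
\Psi(\theta\rho)\le\tfrac14\Psi(\rho)+C\rho^4\e_\ell^2.
\]
By iteration there is $\alpha\in(0,1)$ such that $\Psi(\rho)\le C\rho^{2\alpha}\e_\ell^2$ for $\e_\ell\le\rho\le1/2$. The smallness condition persists, because this bound gives $\rho^{-2}\Psi(\rho)\le C\e_\ell^{2\alpha}$. By Lemma \ref{basic}(i), the mean oscillation of $w_\ell$ on $D_\rho(\pi x_\ell)$ is at most $C\sqrt{\Psi(\rho)}$. So its means at the radii $\rho$ and $\e_\ell$ differ by at most $C\rho^\alpha\e_\ell$. It remains to show that the second mean is $o(\e_\ell)$.

Dilate by $1/\e_\ell$ about $x_\ell$. Now the excess over $D_1$ tends to $0$, and $\nu\to e_n$. Along a subsequence, $\phi$ converges locally in $D_1\times\R$ to a function $\phi_\infty$ of $x_n$ alone, and $\mu\rightharpoonup D_n\phi_\infty$. By (V1) this measure has density at least $\s$ at the origin. Since $\phi_\infty$ is nondecreasing with values in $[0,\s]$, it equals $\s1_{\{x_n>0\}}$. Outside a set of measure $o(1)$ the slices are stacks, so $w\to0$ in measure. Its mean oscillation also tends to $0$, and therefore so does its mean.
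\end{proof}

Fix $s>m-1$ and $\eta>0$. A blow-up may vanish on an open set, so we cannot deduce from (iii) that $\HH^s(S)=0$. We weigh disks instead by
\[
\Gamma_V(D_\rho(y))=\rho^s\Big(\int_{D_{2\rho}(y)\cap D_2}|V|\Big)^\eta.
\]
Let $\mathcal C_t(B)$ be the infimum of the total weights of countable covers of $B$ by disks of radius at most $t$. Call $B$ \textit{negligible} if $\mathcal C_t(B)=0$ for all $t>0$. Sets of zero $\HH^s$ measure are negligible, and so are countable unions of negligible sets.

\begin{proposition}\label{federer}
For every blow-up, $S$ is negligible.
\end{proposition}
\begin{proof}
\textit{Step one: density points.} Let $B_k$ be the set of $x\in S$ such that
\[
\mathcal C_\rho(S\cap D_\rho(x))\le c_1\Gamma_V(D_\rho(x))\qquad\text{for all }\rho\le1/k.
\]
Any set $B_k\cap D_\rho(y)$ is covered by at most $C$ disks of radius $\rho/2$ centered in it, each of weight at most $\Gamma_V(D_\rho(y))$. So $\mathcal C_t(B_k)\le Cc_1\mathcal C_t(B_k)<\infty$ for $t\le1/k$. For a small dimensional constant $c_1$, the set $\bigcup B_k$ is therefore negligible.

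At any other $x\in S$ the inequality fails along some $\rho_k\to0$. Let $(V_k,\La_k,S_k)$ be the corresponding rescalings \eqref{rescale}. We call a subsequential limit $(\hat V,\hat\La,\hat S)$ a \textit{tangent}. Any cover of $\hat S$ by disks of radius at most $1/4$ has a finite subcover by disks meeting $\hat S$. For large $k$ it covers $S_k$, so its $V_k$-weight exceeds $c_1$. The weights converge, and so $\hat S$ is not negligible.

\textit{Step two: homogeneity.} We claim that $\hat Y=Y_{\hat V}$ is homogeneous if the original blow-up is pure, or if $0<\hat\La<\infty$. Translate $x$ to $0$ and write $Y=Y_V$, $P=P_\infty(V)$. Outer and inner variations give, for a.e.\ $\rho$,
\begin{align*}
\int_{D_\rho}(|\nabla Y|^2+P)&=\int_{\pa D_\rho}Y\cdot\pa_\rho Y,\\
\rho\int_{\pa D_\rho}(|\nabla Y|^2+2P)&=\int_{D_\rho}\big((m-2)|\nabla Y|^2+2mP\big)+2\rho\int_{\pa D_\rho}|\pa_\rho Y|^2.
\end{align*}
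In the pure case $|Y|^2$ is subharmonic and does not vanish identically near $0$, so $H_0(\rho)=\int_{\pa D_\rho}|Y|^2>0$. Almgren's frequency $\lambda=\rho\int_{D_\rho}|\nabla Y|^2/H_0$ satisfies
\[
\lambda'=\frac2{\rho H_0}\int_{\pa D_\rho}|\rho\,\pa_\rho Y-\lambda Y|^2,
\]
and so it has a finite limit $\lambda_0$ at $0$. The $V_k$ are locally bounded in $H^1$. By weak lower semicontinuity, $y\cdot\nabla\hat Y(y)=\lambda_0\hat Y(y)$.

If $0<\hat\La<\infty$, the factor $t$ in \eqref{rescale} is comparable to $\rho_k^2$. The Weiss energy
\[
\mathcal W=\rho^{-m-2}\int_{D_\rho}(|\nabla Y|^2+2P)-2\rho^{-m-3}\int_{\pa D_\rho}|Y|^2
\]
satisfies $\mathcal W'=2\rho^{-m-4}\int_{\pa D_\rho}|\rho\,\pa_\rho Y-2Y|^2$, whatever the sign of $P$. It is bounded along $\rho_k$ by Proposition \ref{blowups}(ii). So it has a finite limit at $0$, and $\hat Y$ is $2$-homogeneous.

\textit{Step three: reduction.} Suppose that some blow-up has a set $S$ that is not negligible. If there are pure ones with this property, let $\mathfrak F$ be their family. Otherwise let $\mathfrak F$ consist of all blow-ups with this property. By the previous steps, tangents of members of $\mathfrak F$ belong to $\mathfrak F$ and are homogeneous.

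Choose a homogeneous member for which the subspace $\mathbb L$ of directions leaving $Y$ invariant has maximal dimension. If $\dim\mathbb L\le m-1$, then $\mathbb L$ is negligible, so we can take a tangent at some $x\notin\mathbb L$. If $\lambda_0$ is the degree of $Y$, Euler's identity rescales to
\[
(x+\rho_ky)\cdot\nabla Y_{V_k}(y)=\lambda_0\rho_kY_{V_k}(y).
\]
The tangent is thus invariant along $\mathbb L+\R x$, against maximality. So $Y$ is constant, and so is $|V|=y_L(V)-y_1(V)$. By Proposition \ref{blowups}(iii), $V=0$. But then every set is negligible, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
We return to the cluster. Fix one of the values $\theta=\s_{hk}$, $h\ne k$, and put
\[
\Gamma(B_\rho(y))=\rho^s\,\vv(B_{4\rho}(y))^\eta,
\]
\[
S(\e,\rho_1)=\{x\in U_0:\ \vartheta(x)=\theta,\ \ \mu(B_\rho(x))\le(\theta+\e)\om_m\rho^m\text{ for all }\rho\le\rho_1\}.
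\]

\begin{lemma}\label{cover}
There is $\e>0$ with the following property. Let $\rho_1\le1$, $S=S(\e,\rho_1)$, $x\in S$ and $r\le\e\rho_1$. Then $S\cap B_r(x)$ is covered by finitely many balls centered in $S$, with radii in $[\e r,r/2]$ and total weight at most $\frac12\Gamma(B_r(x))$.
\end{lemma}
\begin{proof}
Take counterexamples for $\e=1/\ell$ and rescale $B_r(x)$ to $B_1$. Let $S_\ell$ be the image of $S\cap B_r(x)$, and let $\vv_\ell$ refer to the rescaled cluster. We have $\e_\ell:=\vv_\ell(B_4)>0$, since otherwise balls of radius $1/2$ centered in $S_\ell$ have zero weight. By (V1) and (V2), along a subsequence the measures converge to a cone of density $\theta$. Moreover $\overline S_\ell$ converges to a compact set $S_\infty$, on which the cone has density at least $\theta$.

We claim that $S_\infty$ has finite covers by small balls $B_{\rho_a}(y_a)$ for which
\[
\limsup_\ell\ \e_\ell^{-\eta}\sum_a\rho_a^s\,\vv_\ell(B_{2\rho_a}(y_a))^\eta
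\]
is arbitrarily small. If the cone is not a hyperplane, then $\HH^s(S_\infty)=0$ by (V2), and the claim follows from the monotonicity of $\vv_\ell$.

If it is a hyperplane, Lemma \ref{flatlimit} gives, after a rotation, a flat sequence with $\s=\theta$. For large $\ell$ we have $\int_{D_2}|w_\ell|\le\e_\ell\to0$, so a subsequence defines a blow-up $(V,\La,S_\infty)$. Since $\vv_\ell(B_{2\rho}((y,0)))\le\int_{D_{2\rho}(y)}|w_\ell|$, the claim follows from Proposition \ref{federer}.

For large $\ell$ these balls cover $S_\ell$. Replace each by at most $C$ balls of radius $\rho_a/4$ centered in $S_\ell\cap B_{\rho_a}(y_a)$. Their quadruples lie in $B_{2\rho_a}(y_a)$. This is a cover of the kind assumed not to exist.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By (V3) it suffices to consider the singular points of $U_0$ where some tangent cone is a hyperplane. By Lemma \ref{flatlimit}, their density is one of the $\s_{hk}$. By Theorem \ref{main2}, each of them belongs to one of the countably many sets
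\[
\Sigma_{\theta,p}=\{x\in U_0:\ \vartheta(x)=\theta,\ \ \vv(B_\rho(x))\ge\rho^p\text{ for infinitely many }\rho=2^{-l}\},\qquad p\in\mathbb N.
\]
Fix $\theta$ and $p$, then $s>m-1$ and $\eta>0$, and let $\e$ be given by Lemma \ref{cover}. The set $\Sigma_{\theta,p}$ lies in the union of the sets $S=S(\e,1/k)$, $k\in\mathbb N$. Fix one of them, and cover it by finitely many balls of radius $\e/k$ centered in it.

Given a small $\rho$, apply Lemma \ref{cover} to every ball of radius greater than $\rho/\e$, and repeat until none is left. We obtain a cover of $S$ with radii in $[\rho,\rho/\e]$, whose total weight is bounded independently of $\rho$. If a ball of this cover contains a point $x$ with $\vv(B_\rho(x))\ge\rho^p$, its weight is at least $\rho^{s+\eta p}$. Such points of $S$ are therefore covered by $C\rho^{-s-\eta p}$ balls of radius $\rho/\e$.

Summing over $\rho=2^{-l}$, $l\ge l_0$, and letting $l_0\to\infty$, we find $\HH^t(\Sigma_{\theta,p}\cap S)=0$ for $t>s+\eta p$. So $\Sigma_{\theta,p}$ has dimension at most $s+\eta p$. Letting $\eta\to0$ and $s\to m-1=n-2$ proves (i).

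In the situation of (ii), the interface between $i$ and $j$ contains a regular point, by (i). Small cylinders centered there have $v=0$ and small excess. Lemma \ref{nucleation} gives $\chi=0$, and the inequality $q_h\ge0$ is the assertion.
\end{proof}

\end{document}
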